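# Uniformization under nonnegative bisectional curvature: Kähler surfaces and pseudoconvex manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write BK for holomorphic bisectional curvature. Chen, Tang and Zhu [CTZ] proved that a complete noncompact Kähler surface is biholomorphic to $\mathbb C^2$ if BK is positive and bounded, volume growth is maximal, and the scalar curvature decays on average. The best later results known to me are the following.

- BK ≥ 0 and maximal volume growth imply $M\cong\mathbb C^n$. This is due to Chau–Tam [CT] for bounded curvature and to Liu [L2] in general; see also Lee–Tam [LT].
- A complete noncompact Kähler surface with positive sectional curvature is $\mathbb C^2$ (Datar–Pingali–Seshadri [DPS1]). So is one with BK > 0 that is simply connected at infinity and has a smooth Lipschitz plurisubharmonic (psh) exhaustion ([DPS1], Wu [W]).
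- BK > 0 implies that $\int\mathrm{Ric}^n$ and $\pi_1$ are finite [DPS2].
- The authors of [DPS2] announce a proof of Yau's conjecture (BK > 0 implies $M\cong\mathbb C^n$) for $n=2$. They also report that OpenAI has announced a proof for all $n$.

This paper treats **nonnegative** curvature, with no assumption on curvature bounds, curvature decay, volume growth or collapsing.

**Theorem A.** *Let $M$ be a complete Kähler $n$-manifold with BK ≥ 0 and universal cover $\tilde M$. Assume either*

1. *$n=2$, or*
2. *$\tilde M$ has a continuous psh exhaustion.*

*Then $\tilde M$ is biholomorphic to $\mathbb C^k\times\Sigma$, where $\Sigma$ is a compact Hermitian symmetric space. If moreover $M$ is noncompact and $\tilde M$ is irreducible (for instance, if BK > 0 at one point), then $M\cong\mathbb C^n$.*

So every complete Kähler surface with BK ≥ 0 is covered by $\mathbb C^2$, $\mathbb C\times\mathbb P^1$, $\mathbb P^1\times\mathbb P^1$ or $\mathbb P^2$. Condition 2 is necessary for the conclusion. It holds whenever the sectional curvature is nonnegative, by the convex exhaustion of Cheeger–Gromoll.

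**Theorem B.** *Let $M$ be any complete Kähler $n$-manifold with BK ≥ 0. Then $\int_M\mathrm{Ric}^n<\infty$. If $\tilde M$ is irreducible, then $\pi_1(M)$ is finite.*

These statements go beyond the announced ones. Previously, an irreducible metric with BK ≥ 0 was known to deform to one with BK > 0 only under extra hypotheses, such as bounded curvature or noncollapsing. I have not seen the announced proofs and do not use them. They may share tools with Section 5 (Ricci flow and holomorphic discs), and I claim no priority for those tools or for the case BK > 0. I do not prove that condition 2 is automatic when $n\ge3$.

**Sources of ideas.** The heat flow of $(1,1)$-forms comes from Ni–Tam [NT], and the compactification scheme from Mok [M1]. Soliton limits are used as in Cao [C] and [CT], and a contracting vector field as in [L2]. Section 5 combines Poletsky's disc envelopes, the envelope method of Alvarez–Lasry–Lions, and a Poisson form of the Ricci flow related to Ustinovskiy's Hermitian curvature flow.

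**Reduction.** The de Rham factors of $\tilde M$ are flat or irreducible, and the compact ones are biholomorphic to Hermitian symmetric spaces [M2]. So from now on we assume:

> **(S)** $M$ is complete, noncompact, simply connected and irreducible (hence not flat), with BK ≥ 0.

## 2. Heat flow and multiplicity estimates

Put $dd^c=i\partial\bar\partial$, $\Delta=\operatorname{tr}_\omega dd^c$, $R=\operatorname{tr}_\omega\mathrm{Ric}$ and $P_t=e^{t\Delta}$. Let $K$ be the canonical bundle. Fix $p\in M$, and put $d=d(p,\cdot)$, $B_r=B(p,r)$ and $E_tw=(P_tw)(p)$.

Let $\langle w\rangle_r$ be the mean of a function or measure $w$ over $B_r$, for $r\ge1$. We say $w$ is *moderate* if $\langle|w|\rangle_r$ grows polynomially, and has *bounded mean* if this quantity is bounded.

Since Ric ≥ 0, the Li–Yau estimates, cutoffs with Laplacian $O(r^{-2})$, and the mean value inequality give the following standard facts.

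- **(F1)** For $w\ge0$ and $1\le t\le s\le2t$, we have $E_tw\le CE_sw$ and
$$c\langle w\rangle_{\sqrt t}\le E_sw\le C\sum_{k\ge0}e^{-c4^k}\langle w\rangle_{2^k\sqrt t}.$$
Also $E_tw\le Ct^{-1/2}\int w$.
- **(F2)** Let $u$ be locally a subharmonic plus a smooth function. If $u^+$ and $(\Delta u)^-$ are moderate, so are $u$ and $\Delta u$. Then $P_tu=u+\int_0^tP_s\Delta u\,ds$, and
$$\langle|\Delta u|\rangle_r\le Cr^{-2}\langle|u|\rangle_{2r}+C\langle(\Delta u)^-\rangle_{2r}.$$
- **(F3)** If $\Delta u\ge-k$ on $B(x,l)$, with $k\ge0$, then $u(x)\le C|B(x,l)|^{-1}\int_{B(x,l)}u^++Ckl^2$.

We use Hörmander's estimate on complete Kähler manifolds [D]. Recall that BK ≥ 0 means exactly that $\log|\xi|^2$ is psh on $T^*M$.

**Lemma 1.** *The heat kernel on $(1,1)$-forms preserves semipositivity and acts on traces as the scalar heat kernel. Let $\Theta$ be a closed real $(1,1)$-current with moderate measure coefficients and trace $\mu$. Then*
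$$P_t\Theta=\Theta+dd^c\int_0^tP_s\mu\,ds .$$
*If $\Theta\ge0$ and $B\Subset M$ is open, then $P_1\Theta\ge c_B\,\mu(B)\,\omega$ on $B$, with $c_B>0$ independent of $\Theta$.*

*Proof.* Since BK ≥ 0, Hamilton's maximum principle shows that the Dirichlet heat flow on bounded domains preserves semipositivity [NT]. Exhaust $M$, and note that the trace commutes with $\Delta$. This gives the first assertion. In particular the kernel is dominated by a constant times the scalar kernel, so $P_t\Theta$ is defined and smooth.

Apply the kernel to a nonzero semipositive form at one point. If the solution had a null vector at time 1, the strong maximum principle [NT, §2] would make its null space a nonzero parallel subbundle at some positive time. This contradicts irreducibility, because the trace is positive. Compactness now gives $c_B$.

It remains to show that $P_t\Theta$ is closed, since then $\partial_tP_t\Theta=dd^cP_t\mu$ by the Kähler identities. Let $\gamma$ be a test 3-form and $\beta=(d^*\gamma)^{1,1}$. Using a partition of unity on the Fourier side, write $e^{-t\lambda^2}=\sum_k\phi_k(\lambda)$, where $\phi_k$ is even, $\hat\phi_k$ is supported in $[-k,k]$, and all Schwartz seminorms of $\phi_k$ are $O(k^{-\infty})$.

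By finite propagation speed, $\beta_k=\phi_k(\sqrt{-\Delta})\beta$ is the $(1,1)$-part of $d^*$ of a smooth form supported in $B_{Ck}$. Hence $\langle\Theta,\beta_k\rangle=0$. Kernel domination gives
$$|\beta_k(x)|\le C|B(x,1)|^{-1/2}\,\|(1-\Delta)^{n+1}\beta_k\|_{L^2}.$$
Since $|B(x,1)|\ge c(1+d(x))^{-2n}$, we get $\sup|\beta_k|=O(k^{-\infty})$. Summing over $k$ gives $\langle\Theta,P_t\beta\rangle=0$. ∎

Put $N(t)=\int_0^tE_sR\,ds$ and $a(t)=N(t)+\frac12\log t$.

**Lemma 2.** *Let $\eta\ne0$ be a holomorphic section of $K^k$, $k\ge0$. Suppose $\int|\eta|^{2\gamma}e^{-u}dV<\infty$, where $\gamma>0$ and $u$ is moderate. Then $E_tu\ge\gamma kN(t)+\frac12\log t-C$ for $t\ge1$.*

*Proof.* The function $v=\gamma\log|\eta|^2$ satisfies $\Delta v\ge\gamma kR$ and $v\le u+e^{v-u}$. By (F2), $E_tv\ge\gamma kN(t)-C$. By Jensen's inequality and (F1), $E_t(v-u)\le\log E_te^{v-u}\le C-\frac12\log t$. ∎

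A Busemann function $b$ is psh, by a theorem of H. Wu. It is not harmonic, since otherwise its gradient would be parallel. So $P_1b$ is strictly psh by Lemma 1. In particular, condition 2 of Theorem A makes $M$ Stein: add $e^{P_1b}$ to the exhaustion and use Narasimhan's theorem.

Hörmander's theorem gives a nonzero holomorphic $n$-form $\Omega_0\in L^2(e^{-CP_1b})$. Lemma 2 and (F1) then yield
$$a(t)\le C\sqrt t,\qquad\langle R\rangle_r\le C/r.\tag{1}$$

Fix $T_k\to\infty$ with $a(2T_k)\le2a(T_k)$. For $w\ge0$ with $\langle w\rangle_r=O(r)$, put
$$\|w\|=\limsup_k E_{T_k}w/a(T_k),$$
and put $\|w\|=\infty$ otherwise. This is subadditive and vanishes on functions of bounded mean. For a holomorphic function $f$, let $\deg f=\|\log^+|f|^2\|$.

Call a holomorphic tensor $\sigma$ *tame* if $\log^+|\sigma|$ has bounded mean. Let $S_j$ be the space of tame sections of $K^{-j}$, $j\ge1$. Then $S_iS_j\subset S_{i+j}$. By (F2), for $0\ne\sigma\in S_j$ and $t\ge2$,
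$$E_t\big|\log|\sigma|\big|\le C_\sigma\, a(t).\tag{2}$$

**Lemma 3.** *There is a constant $C$ such that $\operatorname{ord}_p\sigma\le Cj$ for $0\ne\sigma\in S_j$, and $\operatorname{ord}_pf\le C\deg f$ for holomorphic $f\ne0$. Hence $\dim S_j=O(j^n)$, and any vector space of holomorphic functions of bounded degree is finite-dimensional.*

*Proof.* Let $B$ be a coordinate ball at $p$ and $\nu=\operatorname{ord}_p\sigma$. Put $\Theta=j\,\mathrm{Ric}+dd^c\log|\sigma|^2\ge0$. Lelong's inequality and Lemma 1 give $P_1\Theta\ge c\nu\omega$ on $B$. The function
$$u=\tfrac1jP_1\log|\sigma|^2+\int_0^1P_sR\,ds$$
satisfies $\mathrm{Ric}+dd^cu=P_1\Theta/j$, and $E_tu$ is bounded above. If $\nu/j$ exceeds a fixed constant, Hörmander's theorem, with a logarithmic pole at $p$, gives a nonzero holomorphic function in $L^2(e^{-u})$. This contradicts Lemma 2.

If $\nu=\operatorname{ord}_pf>0$, the same argument gives a nonzero holomorphic $n$-form in $L^2(e^{-u})$, with $u=(C/\nu)P_1\log|f|^2$. Lemma 2 at $t=T_k-1$ gives $\nu\le C\deg f$. ∎

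**Proof of Theorem B.** Let $w=\frac12\int_0^1P_sR\,ds$, which has bounded mean. By Lemma 1, $\theta=\mathrm{Ric}+dd^cw$ is positive and at least $\frac12\mathrm{Ric}$. The space $\mathcal H_j$ of holomorphic sections of $K^{-j}$ in $L^2(e^{-(j+1)w})$ lies in $S_j$.

By the usual peak section construction, the Bergman density $\beta_j$ of $\mathcal H_j$ satisfies $\liminf j^{-n}\beta_j\,dV\ge c_n\theta^n$ pointwise. Since $\int\beta_j\,dV=\dim\mathcal H_j$, Fatou's lemma and Lemma 3 give $\int\mathrm{Ric}^n<\infty$. The general case follows by taking products and quotients.

For large $j$, the function $\beta_j$ is nonzero, integrable and invariant under holomorphic isometries. So any group of deck transformations acting on $M$ is finite. ∎

## 3. The algebraic structure

By Hörmander's theorem, sections in $\mathcal H_j$ realize prescribed jets at finitely many given points when $j$ is large. Let $\mathcal K$ be the field of quotients $\sigma/\sigma'$ with $\sigma,\sigma'\in S_j$.

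Given $q\in M$, choose $\sigma_0,\dots,\sigma_n\in S_m$ such that $\sigma_0(q)\ne0$ and the $z_i=\sigma_i/\sigma_0$ are coordinates at $q$. Suppose $e$ elements of $\mathcal K$, with a common denominator in $S_l$, are linearly independent over $\mathbb C(z)$. Then $e\binom{k+n}n\le\dim S_{km+l}$ for all $k$, so $e\le Cm^n$. Thus $\mathcal K$ is a finite extension of $\mathbb C(z)$.

For $\sigma\in S_m$ we have
$$\Delta\log(1+|\sigma|^2)\ge|\nabla\sigma|^2(1+|\sigma|^2)^{-2}-mR.$$
By (F2) and (1), $\log^+|\nabla\sigma|$ has bounded mean. So the tensors $\alpha_i=\sigma_0^2\,dz_i$ and $\sigma_0^{2n}dz$ are tame, where $dz=dz_1\wedge\dots\wedge dz_n$.

Let $M'$ be the set where $\sigma_0$ and $dz$ are nonzero. For smooth psh $\varphi$ on $M'$, put
$$\mathcal A_\varphi=\Big\{h\in\mathcal O(M'):\ \int|h|^2e^{-\varphi}(1+|z|^2)^{-n-2}|dz|^2dV<\infty\Big\}.$$
We need the Ohsawa–Takegoshi theorem in this setting, where $M'$ is not known to be Stein.

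**Lemma 4.** *For each $x\in M'$ there is $h\in\mathcal A_\varphi$ with $h(x)=1$ and squared norm at most $C_n(1+|z(x)|^2)^{n+2}e^{-\varphi(x)}$.*

*Proof.* After translating $z$, assume $z(x)=0$. Multiplying sections by powers of $\Omega_0$, we find a holomorphic function $f\not\equiv0$ with $X=\{f\ne0\}\subset M'\setminus\{z_1=0\}$. As a closed submanifold of $M\times\mathbb C$, $X$ has a complete Kähler metric.

We use the twisted estimate [D, Ch. 13]. Let $\eta,\lambda$ be smooth, positive and bounded, and suppose
$$\beta=\eta\,dd^c\Psi-dd^c\eta-\lambda^{-1}i\partial\eta\wedge\bar\partial\eta>0.$$
Then for each $\bar\partial$-closed $(n,1)$-form $v$ one can solve $\bar\partial u=v$ with $\int(\eta+\lambda)^{-1}|u|^2e^{-\Psi}\le2\int|v|_\beta^2e^{-\Psi}$. Take
$$\varsigma=1+\log\frac{1+|z|^2}{\epsilon^2+|z|^2},\qquad\eta=\varsigma+\log\varsigma,\qquad\lambda=(1+\varsigma)^2,$$
and $\Psi=\varphi+n\log|z|^2+2\log(1+|z|^2)$. Then
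$$\beta=\eta\,dd^c\Psi-(1+1/\varsigma)\,dd^c\varsigma\ge dd^c\log(\epsilon^2+|z|^2).$$

Let $\chi$ be a cutoff at scale $\epsilon$ around $x$, and $v=\bar\partial\chi\wedge dz$. For small $\epsilon$, we have $\int|v|^2_\beta e^{-\Psi}\le C_ne^{-\varphi(x)}$. Also $|z|^{2n}\varsigma^2\le C_n(1+|z|^2)^n$. So $h\,dz=\chi\,dz-u$ has the stated bound and extends to $M'$. The pole of $\Psi$ forces $h(x)=1$. ∎

**Proposition 5.** *There is a finitely generated algebra $A$ with fraction field $\mathcal K$ and with the following properties. The variety $Z=\operatorname{Spec}A$ is smooth. The set $M_A$ on which all elements of $A$ are holomorphic contains $q$ and maps biholomorphically onto $Z$.*

*Proof.* Take $\varphi=\log\sum|dz_i|^2$ or $\varphi=(n+1)\log|dz|^2$. In both cases $e^\varphi\le(\sum|dz_i|^2)^l$ for some $l$. For $h\in\mathcal A_\varphi$, the section $\sigma=h\sigma_0^{2l+n+2}dz$ satisfies
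$$\int|\sigma|^2\Big(\sum|\alpha_i|^2\Big)^{-l}\Big(\sum|\sigma_i|^2\Big)^{-n-2}dV<\infty.$$
So $\sigma$ extends to a tame section on $M$. Hence $\mathcal A_\varphi$ is a finite-dimensional subspace of $\mathcal K$.

By Lemma 4 there are finitely many $h_a\in\mathcal K$, and $h\in\mathcal K$ with $h(q)=1$, all holomorphic on $M'$, such that
$$\sum|dz_i|^2\le C(1+|z|^2)^{n+2}\sum|h_a|^2,\qquad\int\frac{|h|^2|dz|^{-2n}}{(1+|z|^2)^{n+2}}\,dV<\infty.\tag{3}$$

The field $\mathcal K$ has generators holomorphic at $q$, namely tame sections divided by powers of $\sigma_0$. Let $A$ be the normalization of the algebra generated by these and by $z_i,h_a,h^{\pm1}$. The natural map $\Phi:M_A\to Z$ is an immersion at $q$. As $Z$ is normal of dimension $n$, it is a local isomorphism there. After inverting an element that is nonzero at $q$, we may assume $z:Z\to\mathbb C^n$ is étale.

The complement of $M_A$ is a hypersurface or is empty. The integral in (3) would diverge near a zero of $dz$ in $M_A$, so $\Phi$ is a local biholomorphism. If $\Phi(x)=\Phi(x')$, the induced germ $(M,x)\to(M,x')$ preserves every element of $\mathcal K$. Since $\mathcal K$ separates points, $x=x'$. So we regard $M_A$ as an open subset of $Z$.

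Let $O\Subset Z$ be a ball in the coordinates $z$, with Euclidean metric $g_E$. On $O\cap M_A$, (3) gives $g\ge cg_E$ and $\det g\in L^{n+1}(g_E)$. Hence $g\le C(\det g)g_E$, and the Euclidean gradient of $d$ lies in $L^{2n+2}$.

Next, $d\to\infty$ at $O\cap\partial M_A$. Otherwise there are $x_i\to x\in M\setminus M_A$ with $\Phi(x_i)$ converging in $O$. Since $g\ge cg_E$, short paths in $M_A$ starting at $x_i$ stay in $O$. They reach all points of $M_A$ near $x$. So $\Phi$ is bounded near $x$, hence holomorphic at $x$, a contradiction.

Therefore $\min(d,k)$, extended by the constant $k$, is locally Lipschitz on $O$. By Morrey's inequality its oscillation is bounded independently of $k$. So if $O$ meets $M_A$, it lies in $M_A$. As $Z$ is connected, $M_A=Z$. ∎

**Proposition 6.** *The ring $\mathcal R=\mathcal K\cap\mathcal O(M)$ is factorial, with units $\mathbb C^*$. It separates points and gives local coordinates everywhere. Each $A$ above equals $\mathcal R[1/f]$ for some $f\in\mathcal R$, and $M_A=\{f\ne0\}$. There is a smooth function $\rho$ with*
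$$dd^c\rho=\mathrm{Ric},\qquad E_t|\rho|\le Ca(t)\quad(t\ge2).\tag{4}$$

*Proof.* Each component $Y_i$ of $M\setminus M_A$ lies in the zero set of a tame section. By (1), (2) and (F2), the trace of $[Y_i]$ has mean $O(1/r)$. So the cohomologous forms $P_t[Y_i]$ tend to zero locally uniformly, and $Y_i$ has intersection number zero with every 2-cycle.

Since $\pi_1(M)=1$, linking with $Y_i$ therefore defines a class in $H^1(Z,\mathbb Z)$. Evaluating on meridians shows that these classes are independent. So there are finitely many $Y_i$.

Let $\bar Z$ be a smooth projective compactification of $Z$. The meromorphic map $M\dashrightarrow\bar Z$ is holomorphic outside codimension 2, hence on a simply connected set. The surjection $\pi_1(Z)\to\pi_1(\bar Z)$ is therefore trivial, so $\bar Z$ is simply connected.

Consequently a class in $H^1(Z,\mathbb Z)$ is determined by its residues along the boundary, and these form a principal divisor. So every class is $d\log f/2\pi i$ for a unit $f$ of $A$, unique up to a constant. Applied to the linking classes, this gives $f_i\in\mathcal R$ with $\operatorname{div}f_i=Y_i$. Since $\mathcal R\subset A$, we get $A=\mathcal R[1/\prod f_i]$. A unit of $\mathcal R$ has a logarithm on $M$, so it is constant.

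Any element of $\mathcal K^*$ becomes a unit after localizing $A$. Its divisor on $M$ is therefore a finite sum of principal prime divisors. Hence $\mathcal R$ is factorial, and it inherits separation of points and local coordinates from $\mathcal K$.

Finally, choose $f\in\mathcal K$ with $\operatorname{div}f=\operatorname{div}dz$, and put $\rho=\log|dz/f|^2$. Then (4) follows from (2). ∎

By (1), (4) and (F3), we have $\langle|\rho|\rangle_r\le Cr$ and $\rho\le C(1+d)$.

## 4. Surfaces

Let $n=2$. Choose a finitely generated normal subalgebra of $\mathcal R$ that contains $f$, localizes to $A=\mathcal R[1/f]$, and contains a function nonconstant on each $Y_i$. Let $Z'$ be its spectrum. The map $M\to Z'$ is birational and contracts no curve. By Zariski's main theorem, applied to the charts of Proposition 5, it identifies $M$ with a Zariski open subset of $Z'$.

The complement of a curve in a normal affine surface is affine [N]. So $M$ is an affine surface minus a finite set. If that set were nonempty, $M$ would have two ends and would split by Cheeger–Gromoll. Thus $M=\operatorname{Spec}\mathcal R$. Let $f_1,\dots,f_l$ generate $\mathcal R$.

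Suppose $\eta\neq0$ is a logarithmic $k$-canonical form on a normal crossing compactification. Then $\int|\eta|^{2/k}(1+\sum|f_i|^2)^{-\delta}dV<\infty$ for every $\delta>0$. Lemma 2 and (2) give $a(t)\le C\delta\,a(t)+C_\delta$, which is false for small $\delta$. So the logarithmic Kodaira dimension of $M$ is $-\infty$.

By Fujita and Miyanishi–Sugie [F, MS], a smooth factorial affine surface with constant units and logarithmic Kodaira dimension $-\infty$ is $\mathbb C^2$. Hence **(S) and $n=2$ imply $M\cong\mathbb C^2$.**

## 5. The Kähler–Ricci flow

From now on $M$ satisfies (S) and is Stein.

**Theorem C.** *There is a Kähler–Ricci flow $g_t$, $0\le t<\infty$, of complete metrics with $g_0=g$, such that $H=|\xi|^2_{g_t}$, with $t=|\tau|^2$, is psh on $T^*M\times\mathbb C_\tau$. In particular BK$(g_t)\ge0$. For small $t>0$, BK$(g_t)>0$.*

### 5.1 Construction

The complex Hessian comparison theorem gives $dd^c(d^2)\le C\omega$ as currents. By Lemma 1, the function $\varrho=(P_1d^2)^{1/2}$ satisfies
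$$dd^c\varrho^2\le C\omega,\qquad|\nabla\varrho|\le C,\qquad|\varrho-d|\le C.$$

The positive current $C\omega-dd^c(d^2)$ has trace of bounded mean. So $dd^cP_{r^2}d^2$ is bounded on balls of radius comparable to $r$. Composing $r^{-2}P_{r^2}d^2$ with a fixed function gives cutoffs $\chi_r$, equal to 1 on $B_r$ and supported in $B_{C_1r}$, with $|\nabla\chi_r|^2+|dd^c\chi_r|\le Cr^{-2}$.

Fix $T$. For suitable constants, $\Lambda=C(\varrho^2+C'(1+T)^2)^{1/2}$ satisfies
$$\Lambda\ge\log(e^\rho+1)+n\log2,\qquad(1+T)\,dd^c\Lambda\le\omega/2.$$

**Lemma 7.** *There is a smooth solution on $M\times[0,\infty)$ of*
$$\dot\psi=F-\rho,\qquad F=\log(\omega_t^n/\omega^n),\qquad\omega_t=\omega+dd^c\psi,\qquad\psi(0)=0,$$
*which is concave in $t$ and has $0<\omega_t\le\omega$. For $t\le T$,*
$$-t\Lambda\le\psi\le-t\rho,\qquad0\le-F\le(1+t)(\Lambda-\rho).$$

*Proof.* Let $\gamma_\epsilon$ be smooth and concave on $\mathbb R$, equal to $\log$ on $[\epsilon,1/\epsilon]$, with derivative between two positive constants. Put $G(u)=\sum\gamma_\epsilon(\lambda_i)$, where the $\lambda_i$ are the eigenvalues of $\omega+dd^cu$. Put $\rho_\epsilon=\log(e^\rho+\epsilon)$, which is psh.

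The equation $\dot u=G(u)-\rho_\epsilon$ is concave and uniformly parabolic. It has the subsolutions $-t\Lambda$ and $-(1+t)\Lambda$, and the supersolution $-t\rho_\epsilon$. Exhaustion and the Evans–Krylov theory give a smooth solution with $-t\Lambda\le u\le-t\rho_\epsilon$. The barrier $\varrho^2+C_\epsilon t$ gives the comparison principle for functions of linear growth, so $u$ is unique and exists for all time. We make three comparisons.

*First,* $(1-h)u-h(1+t)\Lambda$ is a subsolution, so it lies below $u(t+h)$. Letting $h\to0$ gives
$$G(u)\ge(1+t)(\rho_\epsilon-\Lambda).\tag{5}$$
We also have
$$\sum\big(\lambda_i-1-\gamma_\epsilon(\lambda_i)\big)=\Delta u-G(u).\tag{6}$$
Each summand is nonnegative and grows linearly in $|\lambda_i|$. By (5) and (F2), $dd^cu$ is moderate.

*Second,* $G(P_su)\ge P_sG(u)$. Indeed, the kernel in Lemma 1 preserves positivity and traces, and it fixes $\omega$. So the eigenvalues of $\omega+dd^cP_su$ are doubly stochastic averages of the $\lambda_i$, and Jensen's inequality applies. Since $P_s\rho_\epsilon\ge\rho_\epsilon$, the function $P_su$ is a subsolution. Thus $P_su\le u$, and $G(u)\le\Delta u\le0$.

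*Third,* since $G(u)\le0$, the function $\frac12u(2t)$ is a subsolution. So $u(2h)\le2u(h)$. Comparing once more gives $\frac12(u(t)+u(t+2h))\le u(t+h)$, so $u$ is concave in $t$.

By (5), (6) and $\Delta u\le0$, the $\lambda_i$ stay locally in a compact subset of $(0,\infty)$ as $\epsilon\to0$. So the truncation is eventually inactive on compact sets, and a subsequence converges smoothly to a solution $\psi$. The forms $\omega_t$ solve the Kähler–Ricci flow, with scalar curvature $-\ddot\psi\ge0$ and $\omega_t\le n\omega$.

Put $\Box=\partial_t-\Delta_{g_t}$, $\Upsilon=\operatorname{tr}_{\omega_t}\omega$ and $Q=\psi-t\dot\psi+nt$. Then $Q\ge0$ by concavity, and $\Box Q=\Upsilon$. So $v_0=\varrho^2+CQ$ is proper and satisfies $\Box v_0\ge0$.

The logarithm of the largest eigenvalue of $g_t$ relative to $g$ is a subsolution of $\Box$. To see this, extend an eigenvector to a local holomorphic field $X$ that is $g$-parallel at the given point. There $\Box\log|X|^2_{g_t}\le0$, and $dd^c\log|X|_g^2\le0$ because BK ≥ 0. This subsolution is bounded above, so comparison with $\delta v_0$ for $\delta\to0$ gives $\omega_t\le\omega$. ∎

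Let $\gamma=1/(n+1)$. Apply (F3) on balls of radius $r(t/r)^{\gamma/2}$, using $\Delta\psi\ge-n$ and $\langle\psi^+\rangle_r\le Ctr$. Together with $\psi\ge-t\Lambda$, this gives
$$|\psi|\le Ct^\gamma r^{2-\gamma}\quad\text{on }B_r,\qquad t\le T,\ r\ge1+T.\tag{7}$$

### 5.2 Barriers at infinity

**Lemma 8.** *There are smooth $w_j\ge0$ on $M\times[0,T]$ such that $\Box w_j\ge0$, $w_j\to0$ locally uniformly, and $w_j\ge1+|F|$ outside a compact set depending on $j$.*

*Proof.* The function $v=v_0-F$ is moderate. It satisfies $\Box v\ge0$, because $\Box(-F)=\operatorname{tr}_{\omega_t}\mathrm{Ric}(\omega)$.

Multiply $v(0)$ and $\Box v$ by compactly supported cutoffs increasing to 1. Let $v_j$ be the minimal solution of the linear equation with these data. Each $v_j$ is bounded and $v_j\le v$. The functions $w_j=v-v_j$ decrease to a moderate $h\ge0$ with $\Box h=0$ and $h(0)=0$. It remains to show that $h=0$.

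By (7), choose $D=Cr^{2-\gamma}$ with $|\psi|\le D/2$ on $B_{C_1r}$. Put $\phi=\chi_r^2(1+\psi/D)^{1/2}$. We have $\Delta_{g_t}\psi=n-\Upsilon$ and $\dot\psi\le\psi/t$. Concavity of the square root absorbs the cross term, and we get
$$(\partial_t+\Delta_{g_t})\phi\le Ct^{\gamma-1}\phi-cD^{-1}\Upsilon\chi_r^2+Cr^{-2}\Upsilon\,1_{B_{C_1r}}.$$

Since the scalar curvature is nonnegative, $\frac d{dt}\int h\phi\,dV_t\le\int h(\partial_t+\Delta_{g_t})\phi\,dV_t$. Gronwall's lemma shows that $I(r)=\int_0^T\!\int_{B_r}h\Upsilon\,dV_t\,dt$ satisfies
$$I(r)\le Cr^{-\gamma}I(C_1r).$$
But $\Upsilon\,dV_t\le n\,dV$, so $I$ grows polynomially. Iterating gives $I=0$. ∎

### 5.3 The disc envelope

Let $\Pi=\sum\partial_{x_i}\wedge\partial_{\xi_i}$ be the holomorphic Poisson tensor on $T^*M$. For a semipositive Hermitian form $L$ on a tangent space of $T^*M$, let $|\Pi|_L^2$ be its squared seminorm. A computation in $g_t$-normal coordinates shows that, for any function $w$ on $M$,
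$$L=dd^c(H+w)\ge0\quad\Longrightarrow\quad|\Pi|_L^2=\dot H+\Delta_{g_t}w.\tag{8}$$
Here and in Lemma 9, $dd^c$ is taken on $T^*M$ at fixed $t$.

Now let $L'$ be a Hermitian form that is positive on the vertical space $T_x^*M$. Minimizing $L'$ over lifts gives a form on $T_xM$. Let $\mathcal F(L')$ be its trace against the vertical part of $L'$. The function $\mathcal F$ is continuous. For any Kähler–Ricci flow and any constant $c>0$, we have $\mathcal F(dd^c(cH))=c^2\dot H$. We claim
$$L'\le L,\quad L>0\quad\Longrightarrow\quad\mathcal F(L')\le|\Pi|^2_L.\tag{9}$$

Choose a vertical $L$-orthonormal basis $f_i$ that diagonalizes $L'$, with eigenvalues $\mu_i\in(0,1]$. Write $\Pi=\sum e_i\wedge f_i$. Replacing $e_i$ by $e_i+\sum s_{ij}f_j$, with $(s_{ij})$ symmetric, we can make $x_{ij}=L(e_i,f_j)$ antisymmetric. Then
$$|\Pi|_L^2=\sum L(e_i,e_i)+\sum|x_{ij}|^2\ge\sum\mu_iL'(e_i,e_i)\ge\mathcal F(L').$$

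Fix a proper embedding $\iota=(\iota_a)$ of $M$. Since $M$ is Stein, there are holomorphic vector fields $X_a$ with $\sum X_a\otimes d\iota_a=\mathrm{Id}$. Embed $\mathcal X=T^*M\times\{|\tau|^2\le T\}$ as a closed subset of Euclidean space by $(\iota(x),\xi(X_a),\tau)$.

A *disc* is a holomorphic map $f=(x,\xi,\tau)$ from the unit disc to $\mathcal X$ that lies in the Hardy space $\mathsf H^2$ and has $\iota\circ x$ bounded. Write $\oint$ for the mean over the unit circle, and put
$$U(y)=\inf\Big\{\oint H\circ f:\ f(0)=y\Big\}.$$
Let $U_*$ be its lower semicontinuous regularization.

The function $H_0=|\xi|_g^2$ is psh and $H_0\le H$, so $H_0\le U_*\le H$. Also $U_*$ is 2-homogeneous in $\xi$ and is a nondecreasing function of $t$. For the last point, multiply $\tau$ by a Blaschke factor.

**Lemma 9.** *Suppose a smooth function $\phi(x,\xi,t)$, strictly psh in $\xi$, touches $U_*$ from below at $y_0$, where $0<t_0<T$. Then $\dot\phi\ge\mathcal F(dd^c\phi)$ at $y_0$.*

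*Proof.* By monotonicity, $\dot\phi(y_0)\ge0$. We may assume the contact is strict on a closed neighbourhood of $y_0$, and we only use discs centred there.

*Step 1: a minimizing disc.* There are discs $f_i$ with $f_i(0)\to y_0$ and $\oint H\circ f_i-\phi(f_i(0))\to0$. For each $i$, take $w$ from Lemma 8 with $\oint w\circ f_i\le1/i$. Then take $A>1$ such that $\varrho<A$ on $f_i$, and $w\ge1+|F|$ on $\{\varrho\ge A\}$. Put
$$b=\frac{(\varrho-A)_+^4}{A+1-\varrho},$$
with $b=\infty$ where $\varrho\ge A+1$. Define
$$J(f)=\oint(H+w+b)\circ f-\phi(f(0)).$$
Then $J(f_i)\to0$ and $J(f)\ge\oint(w+b)\circ f+(U_*-\phi)(f(0))$.

The sublevel sets of $J$ are closed and bounded in $\mathsf H^2$, by the maximum principle and Fatou's lemma. By Stegall's variational principle [S], $J+\operatorname{Re}\ell$ attains its minimum on a large closed ball for some arbitrarily small linear functional $\ell$. For small $\ell$ the minimizer $f$ is interior. As $i\to\infty$ we can arrange
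$$f(0)\to y_0,\qquad\oint(w+b)\circ f\to0,\qquad\ell\to0.\tag{10}$$

*Step 2: variation of time.* Put $V=H+w$. Let $h\in\mathsf H^2$ have $h(0)$ real and boundary real part equal to the indicator of $\{\dot V\circ f>0\}$. Replace $\tau$ by $\tau e^{-sh}$, $s\ge0$, and differentiate at $s=0$. Since $0\le h(0)\le1$, minimality gives
$$\oint t\,(\dot V)^+\le t_0\dot\phi(y_0)+o(1).\tag{11}$$

*Step 3: second variation.* Let $Y_1,\dots,Y_m$ be the cotangent lifts of the $X_a$ together with the vertical fields given by the $d\iota_a$. They span the tangent bundle of $T^*M$, and their flows are affine in $\xi$. From $\sum X_a\otimes d\iota_a=\mathrm{Id}$ we get $\Pi=\sum_{k<l}\pi_{kl}Y_k\wedge Y_l$, with $\pi$ holomorphic and affine in $\xi$.

Use the $Y_k$ to pull Levi forms back to $\mathbb C^m$. Let $L_\zeta$ be the Levi form of $V+b$ at the boundary point $f(\zeta)$, and let $L'$ be that of $\phi$ at $f(0)$. Then $|L_\zeta|\le C_i(1+|\xi|^2+b^3)$, so $\log^+|L_\zeta|$ is integrable.

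Let $c$ be a bounded holomorphic map to $\mathbb C^m$ with $|c|\le C(1+b)^{-3}$ on the circle. Move each $f(\zeta)$ along $\sum c_k(\zeta)Y_k$ for a small complex time $s$. The bound on $c$ lets us differentiate $J$ twice under the integral, and $\operatorname{Re}\ell$ is harmonic in $s$. Hence
$$L'(c(0))\le\oint L_\zeta(c(\zeta)).\tag{12}$$

Let $o_k$ be the outer function with modulus $\min(1,k(1+b)^{-3})$. Then $|o_k(0)|\to1$. In (12), take $c=\zeta\,o_1P(\zeta)e$ for arbitrary polynomials $P$ and constant vectors $e$. This shows that $L_\zeta\ge0$ almost everywhere.

Fix $\eta>0$. The matrix $(L_\zeta+\eta I)^{-1}$ is bounded and has integrable log-determinant. By the Wiener–Masani theorem [WM], it equals $\Psi\Psi^*$ for a bounded holomorphic matrix $\Psi$ with outer determinant. Take $c=o_k\Psi e$ in (12) and let $k\to\infty$. This gives
$$L'\le L^\sharp:=(\Psi(0)\Psi(0)^*)^{-1}.$$

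Apply (9) to the quotient form that $L^\sharp$ induces on the tangent space. The bivector $(\Lambda^2\Psi^{-1})(\pi\circ f)$ lies in the Smirnov class, so the logarithm of its norm has the submean property. Therefore
$$\mathcal F(dd^c\phi)(f(0))\le|\pi(f(0))|^2_{L^\sharp}\le\exp\oint\log|\pi|^2_{L_\zeta+\eta I}.$$
Let $\eta\to0$. Using (8), $\Box w\ge0$ and the subharmonicity of $\log t$, we obtain
$$\big(t\,\mathcal F(dd^c\phi)\big)(f(0))\le\exp\oint\log\big(t(\dot V)^++T(\Delta_{g_t}b)^+\big).\tag{13}$$

*Step 4: removing the barrier.* Since $\Upsilon\le ne^{|F|}$, we have $\Delta_{g_t}b\le C(1+b)^3e^{|F|}$, with $C$ independent of $i$. On the support of $b$ we have $w\ge1+|F|$. So for each $\delta>0$,
$$\log\big(1+T(\Delta_{g_t}b)^+/\delta\big)\le C_\delta(w+b).$$
By Jensen's inequality, the right side of (13) is at most
$$\Big(\delta+\oint t(\dot V)^+\Big)\exp\Big(C_\delta\oint(w+b)\Big).$$
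Use (10) and (11), let $i\to\infty$, and then let $\delta\to0$. ∎

### 5.4 Proof of Theorem C

*Approximating flows.* Let $u\ge0$ be a smooth strictly psh exhaustion, and let $c_j\to\infty$ be regular values. On $\Omega_j=\{u<c_j\}$ put
$$\psi^j_0=\log\frac{c_j}{c_j-u},\qquad\omega^j=\omega+dd^c\psi_0^j.$$
This is a complete metric of bounded geometry [CY]. Computing its volume form gives
$$\mathrm{Ric}(\omega^j)=-(n+1)\,dd^c\psi^j_0+dd^ck_j,$$
with $k_j$ smooth on $\bar\Omega_j$.

Lott and Zhang [LZ] proved that the flow from such a metric exists with bounded curvature up to time $S$ if $\omega^j-S\,\mathrm{Ric}(\omega^j)+dd^ck\ge c\,\omega^j$ for some $c>0$ and some $k$ that is bounded with all its derivatives. Taking $k=Sk_j$, we get a flow $\omega+dd^c\psi^j$ for all time, with bounded curvature on finite intervals. Here $\psi^j$ solves the equation of Lemma 7 with initial value $\psi_0^j$.

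*We claim $\psi^j\to\psi$ locally uniformly.* Since $\psi^j\to\infty$ at $\partial\Omega_j$, the maximum principle gives $\psi^j\ge\psi$.

On $\{\varrho<r\}$, the function $b_r=\varrho^2/(r^2-\varrho^2)$ satisfies $\Delta b_r\le Cr^{-2}(1+b_r)^3$. For large $r$,
$$n\log\big(1+CTr^{-2}(1+b_r)^3\big)\le b_r+C'r^{-2}.$$
So $t(-\rho+b_r+C'r^{-2})$ is a supersolution, and $\limsup\psi^j\le-t\rho$ locally uniformly.

The proof of (7) now gives $\psi^j\le Cr^{2-\gamma}$ on $B_r$ for large $j$. By concavity of $\log\det$, we have $\Box(\psi^j-\psi)\le0$. Hence $\psi^j-\psi\le Cr^{-\gamma}v_0+o(1)$ on $B_r$. Letting $j\to\infty$ and then $r\to\infty$ proves the claim.

*Comparison.* Let $H^j$ be the squared cotangent norm of the $j$-th flow. We have $H^j\le H_0\le U_*$ at $t=0$ and near $\partial\Omega_j$. Also $|\dot H^j|\le D_jH^j$ on $[0,T]$ for some constant $D_j$.

Suppose $H^j>U_*$ somewhere with $t<T$. Then $(T-t)e^{-D_jt}\log(H^j/U_*)$ has a positive interior maximum $m$. Put $\alpha=me^{D_jt}/(T-t)$. The function $e^{-\alpha}H^j$ touches $U_*$ from below, and Lemma 9 gives
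$$\dot\alpha\le(1-e^{-\alpha})\dot H^j/H^j\le D_j\alpha.$$
This is false, so $H^j\le U_*$.

Take a small disc $f$ over a coordinate chart, and translate it in the base variable. For every constant vector $v$,
$$\oint H\circ f\ge H^j(f(0))\ge2\operatorname{Re}\xi(0)(v)-|v|^2_{g^j_t}.$$
The metrics $g^j_t$ converge to $g_t$ as distributions. Passing to the limit and maximizing over $v$ gives $\oint H\circ f\ge H(f(0))$. So $H$ is psh. By homogeneity, $\log H$ is psh too.

*Harnack inequality.* Write $R(x,t)$ for the scalar curvature of $g_t$. In normal coordinates, plurisubharmonicity of $H$ is Cao's matrix Harnack inequality
$$\partial_tR_{i\bar j}+R_{i\bar k}R_{k\bar j}+\nabla_vR_{i\bar j}+\nabla_{\bar v}R_{i\bar j}+R_{i\bar jv\bar v}+R_{i\bar j}/t\ge0.\tag{14}$$
Take the trace and integrate along paths. For $t_1<t_2$ this gives
$$t_1R(x,t_1)\le t_2R(p,t_2)\exp\frac{C\,d_{t_1}(x,p)^2}{t_2-t_1}.\tag{15}$$

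*Completeness.* Put $s(t)=-F(p,t)=\int_0^tR(p,t')\,dt'$. The bound $\psi(p,T)\ge-CT(1+T)$ and the monotonicity of $s$ give $s(t)\le C(1+t)$. Since $tR(p,t)$ is nondecreasing, $tR(p,t)\le s(et)\le C(1+t)$. Then (15) gives
$$tR(x,t)\le C\big(1+t+d_t(x,p)^2\big).$$

Let $D(t)$ be the $g_t$-distance from $p$ to $M\setminus B_r$. The Hamilton–Perelman distance estimate, applied along a minimizing geodesic, gives $\dot D\ge-C_T(1+D)/\sqrt t$ on $(0,T]$. So $1+D(t)\ge c_T(1+r)$, and $g_t$ is complete.

*Strict positivity.* By (S), $g$ is neither symmetric nor Ricci-flat. By Berger's theorem its holonomy is $U(n)$. By Ambrose–Singer, the same holds for $g_t$ when $t$ is small.

For $t>0$, the set of pairs of vectors with zero bisectional curvature is invariant under parallel transport. This is the local strong maximum principle of Brendle–Schoen [BS]; see [Wi, Appendix] for the Kähler case. If such a pair of nonzero vectors existed, averaging over $U(n)$ would give zero scalar curvature everywhere. Then $g_t$ would be flat, a contradiction. ∎

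## 6. Uniformization

Replace $g$ by $g_t$ for a small $t>0$, and redo the preceding constructions for this metric. We may then assume BK$(g)>0$.

From $\Delta\psi\ge-n$ and $\psi\le-t\rho$ we get
$$-t\rho(p)-ts(t)-nt\le E_t\psi(\cdot,t)\le-t\rho(p)-tN(t).$$
So $N(t)\le n+s(t)$.

Suppose first that $tR(p,t)$ is bounded. Then $a(t)=O(\log t)$, so by (2) and (F3) all elements of $\mathcal R$ have polynomial growth. Liu proved that under (S) a nonconstant holomorphic function of polynomial growth forces maximal volume growth [L1], and that maximal volume growth forces $M\cong\mathbb C^n$ [L2]. So we may assume $tR(p,t)\to\infty$.

### 6.1 A soliton limit

**Lemma 10.** *There are $t_k\to\infty$ such that, with $R_k=R(p,t_k)$, the manifolds $(M,R_kg_{t_k},p)$ converge smoothly to a complete steady gradient Kähler–Ricci soliton with $\mathrm{Ric}>0$. Its potential has a critical point at the base point.*

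*Proof.* *Choice of times.* Regard $tR(p,t)$ as a nondecreasing function $m(s)$ of $s=s(t)$. Since $d\log t=ds/m$, we have $\liminf m(s)/s^2=0$. Minimizing $m(s)/s^2$ on longer and longer intervals gives $b_k\to\infty$ with
$$m(b_k)\le b_k^2,\qquad m(s)\ge(s/b_k)^2m(b_k)\quad(1\le s\le b_k).\tag{16}$$

On $[b_k/2,b_k]$, the function $\log m$ varies by at most $\log4$. So there is a subinterval, of length tending to infinity but $o(m(b_k))$, on which it varies by $o(1)$. On it $\log t$ also varies by $o(1)$. Let $s_k=s(t_k)$ be its midpoint.

For the rescaled flows $R_kg(t_k+t/R_k)$, the scalar curvature at $p$ tends to 1, locally uniformly in $t\in\mathbb R$. By (15), it is at most $1+o(1)$ at bounded distance from $p$. Shi's local estimates bound all derivatives of the curvature there.

*Pinching at $p$.* By [TY, Prop. 1.2], these bounds give holomorphic immersions $\Xi_k$ of the unit ball, with $\Xi_k(0)=p$, such that $\Xi_k^*(R_kg_{t_k})$ is uniformly equivalent to the Euclidean metric.

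Let $\ell\le0$ be a compactly supported function, smooth away from $p$ and equal to $\log|z|^2$ in coordinates near $p$. Since BK$(g)>0$, the function $\log|\xi|_g^2+c\ell$ is psh for some $c>0$. Since $F(p,t_k)=-s_k$, some linear disc $f$ in the chart $\Xi_k$ has $|f'(0)|_g^2\ge c'e^{s_k/n}/R_k$.

Extend a $g$-unit covector $\xi$ at $p$ to a constant form $\alpha$ in the chart. Along $f$, the function
$$\log|\alpha|_g^2+c\,(\ell\circ f-\log|\zeta|^2)$$
is subharmonic. Since $g_{t_k}\le g$, it is at most $h(t_k)+C$, where $h(t)=\log|\xi|^2_{g_t}$. Evaluate at $\zeta=0$ and use $R_k\le4s_k^2$. This gives $h(t_k)\ge2\kappa s_k$ for large $k$, with $\kappa>0$ independent of $\xi$ and $k$.

The function $h$ is convex in $\log t$, and $h\le s$. Define $t'$ by $s(t')=\kappa s_k$. By (16), $\log(t_k/t')\le4s_k/(\kappa^2m(s_k))$. Convexity gives $t_k\dot h(t_k)\ge\kappa^3m(s_k)/4$. That is,
$$\mathrm{Ric}(p,t_k)\ge\tfrac14\kappa^3R_k\,g_{t_k}.$$

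*Noncollapsing.* Pull the rescaled flows back to a fixed ball by $\exp_p$, and pass to a limit. The limit satisfies $R\le1=R(0,t)$, $\mathrm{Ric}(0,0)>0$, and (14) without the term $R_{i\bar j}/t$.

At the origin, the semipositive matrix $\partial_t\mathrm{Ric}+\mathrm{Ric}^2$ has trace $\partial_tR=0$, so it vanishes. Hence $R_{,i\bar j}=-(\mathrm{Ric}^2)_{i\bar j}$ there, and the Ricci eigenvalues $\lambda_i$ at the origin are constant in time. Differentiating $\Delta R=-|\mathrm{Ric}|^2$ in time at the origin gives $\Delta\partial_tR=\sum\lambda_i^3$.

By the trace of (14), the function $\partial_tR-|\partial R|^2_{\mathrm{Ric}}$ is nonnegative, and it vanishes at the origin. Its Laplacian there is $-\sum\lambda_i^{-1}|R_{,ij}|^2$. So $R_{,ij}=0$, and the origin is a nondegenerate maximum of $R$.

For large $k$, the pulled-back scalar curvature therefore has exactly one critical point in a fixed small ball, and this point tends to 0. A very short geodesic loop at $p$ would give a nontrivial local deck transformation fixing that point, which is impossible. So the injectivity radius at $p$ is bounded below.

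*The limit.* Hamilton's compactness theorem gives a complete eternal limit with BK ≥ 0 and $R\le1$, with equality at the base point $p_\infty$. By the strong maximum principle, $\mathrm{Ric}>0$ everywhere. By Cao's theorem [C], the universal cover of such a solution is a steady gradient soliton: $\mathrm{Ric}=dd^cf$ and $f_{,ij}=0$.

The potential $f$ is strictly convex, and $R+|\nabla f|^2$ is constant. Every lift of $p_\infty$ is critical for $R$, hence for $f$. So there is only one lift, and the covering is trivial. ∎

Normalize $f(p_\infty)=0$. Then $f$ grows linearly, and the holomorphic field $X_\infty=\nabla^{1,0}f$ is bounded. It vanishes at $p_\infty$, with linear part $\mathrm{Ric}(p_\infty)>0$.

### 6.2 A contracting vector field

**Lemma 11.** *For each fixed $t$, $\|\,|F(\cdot,t)|\,\|=0$.*

*Proof.* On $\mathcal E=\{|F|>1\}$ we have $-\Delta\psi\ge c$. Since $\Delta\psi\le0$ and $\langle|\psi|\rangle_r\le Cr$, (F2) gives $\langle1_{\mathcal E}\rangle_r\le C/r$.

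Since $\mathrm{Ric}(g_t)\ge0$, we have $\Delta|F|\ge-R$. So for $0<\delta<1/2$,
$$|F|\le1+1_{\mathcal E}\,P_{\delta T_k}|F|+\int_0^{\delta T_k}P_sR\,ds.$$
From $\langle|F|\rangle_r\le Cr$ and the Gaussian bound,
$$P_{\delta T_k}|F|\le C_\delta\sqrt{T_k}\,\big(1+d/\sqrt{T_k}\big)^{2n+1}.$$
Applying $E_{T_k}$ and (F1) gives $E_{T_k}|F|\le C_\delta+C\delta\,a(2T_k)$. Divide by $a(T_k)$, let $k\to\infty$, and then let $\delta\to0$. ∎

**Lemma 12.** *There is a holomorphic vector field $X$ on $M$ with $\|\log^+|X|\|=0$, having a zero $o$ at which all eigenvalues have positive real part.*

*Proof.* Let $\mathcal V_\epsilon$ be the space of holomorphic fields with $\|(\log|X|^2-\epsilon\rho^+)^+\|=0$. For a holomorphic function $u$ of finite degree, apply (F2) to
$$\Delta\log(1+|u|^{2\delta})=\delta^2|u|^{2\delta-2}|du|^2(1+|u|^{2\delta})^{-2}.$$
The right side has bounded mean. Taking logarithms and letting $\delta\to0$ gives
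$$\|(\log|du|^2-\log^+|u|^2)^+\|=0.\tag{17}$$

Let $u_1,\dots,u_n\in\mathcal R$ be coordinates at some point. By (4) and (17), the functions $Xu_i$ with $X\in\mathcal V_1$ have bounded degree. So $\mathcal V_1$ is finite-dimensional by Lemma 3, and the spaces $\mathcal V_\epsilon$ stabilize as $\epsilon\to0$. Fix $\epsilon<1$ in the stable range. Every $X\in\mathcal V_\epsilon$ then has $\|\log^+|X|\|=0$.

Fix a large $A$. For large $k$, use Lemma 10 to identify $\{f\le A+3\}$ with a domain in $(M,R_kg_{t_k})$. The function $\rho_k=\rho-F(\cdot,t_k)$ is a Ricci potential for this metric, so $dd^c(\rho_k-f)\to0$ on the domain. The domain is contractible. By the Poincaré lemma there are functions $h_k$ on it with $\operatorname{Re}h_k=\rho_k-f$ and $\bar\partial h_k\to0$ smoothly.

Choose a smooth convex $\mu$ with $\mu(s)=s/2$ for $s\le A-1$, $\mu''\ge1/4$ on $[A,A+1]$, and $\mu'=1$ for $s\ge A+2$. Extend $\mu(f)-f$ to $M$ by a constant. For large $k$, the weight
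$$\varphi_k=\epsilon\big(\rho_k+\mu(f)-f\big)$$
is strictly psh on $M$.

Let $\chi$ decrease from 1 to 0 on $[A,A+1]$. Let $Y_k$ be the $(1,0)$-part of $\chi(f)e^{\epsilon h_k/2}X_\infty$. In the rescaled metric,
$$\limsup_k\int|\bar\partial Y_k|^2_{dd^c\varphi_k}e^{-\varphi_k}\le C\epsilon^{-1}e^{-\epsilon A/2}\operatorname{Vol}\{f\le A+1\}.$$
The right side tends to 0 as $A\to\infty$.

By the Demailly–Skoda theorem, BK ≥ 0 makes $TM\otimes K^{-1}$ Nakano semipositive. So Hörmander's theorem corrects $Y_k$ to a holomorphic field $X$, with squared error in $L^2(e^{-\varphi_k})$ at most the integral above. Take $A$ large and then $k$ large. Elliptic estimates show that $e^{-\epsilon h_k/2}X$ is $C^1$-close to $X_\infty$ on $\{f<1\}$. Hence a constant multiple of $X$ has a zero of the required type.

Finally, write $F=F(\cdot,t_k)$. We have $|X|^2_g\le e^{|F|}|X|^2_{g_{t_k}}$ and $dV_{t_k}=e^{-|F|}dV$. So $\log|X|_g^2$ is at most $\epsilon\rho+3|F|$ plus an integrable function. By Lemma 11, $X\in\mathcal V_\epsilon$. ∎

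### 6.3 End of the proof of Theorem A

Let $\mathcal P\supset\mathcal R$ be the algebra of holomorphic functions of finite degree. By (17) and Lemma 12, every linear combination of $u,Xu,X^2u,\dots$ has degree at most $\deg u$. By Lemma 3, these functions span a finite-dimensional space. Hence $\mathcal P$ is the direct sum of the generalized eigenspaces $\mathcal P_\lambda$ of $X$.

Let $\mathfrak m$ be the maximal ideal of the local ring at $o$. The eigenvalues of $X$ on $\mathfrak m^k/\mathfrak m^{k+1}$ have real part at least $ck$. Thus $\mathcal P_0=\mathbb C$, and for each $\lambda$ we have $\mathcal P_\lambda\cap\mathfrak m^k=0$ when $k$ is large.

Choose generalized eigenfunctions $\zeta_1,\dots,\zeta_n$ that are coordinates centred at $o$. The leading Taylor term of any $u\in\mathcal P_\lambda$ is a combination of monomials in $\zeta$ that belong to $\mathcal P_\lambda$. Subtract it and repeat. The process stops, so
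$$\mathcal P=\mathbb C[\zeta_1,\dots,\zeta_n].$$

Since $\mathcal R$ separates points, $\zeta:M\to\mathbb C^n$ is injective, hence an open embedding. Consider a chart $M_A=\{u\ne0\}$ from Proposition 6. The inclusion $A\subset\mathbb C[\zeta][1/u]$ defines a map from $\{u\ne0\}\subset\mathbb C^n$ to $M_A$. By analytic continuation this map is inverse to $\zeta$. So $\zeta(M)$ is Zariski open in $\mathbb C^n$.

Since $M$ is Stein, the complement of $\zeta(M)$ is empty or a hypersurface. Since $M$ is simply connected, it is empty. Hence **(S) and Steinness imply $M\cong\mathbb C^n$.**

Together with Section 4 and the reduction in Section 1, this proves the first assertion of Theorem A. If $M$ is noncompact and $\tilde M$ is irreducible, then $\tilde M\cong\mathbb C^n$, and $\pi_1(M)$ is finite by Theorem B. No nontrivial finite group acts freely on $\mathbb C^n$, so $M\cong\mathbb C^n$. ∎
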